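# Optimal erasure scaling of Reed–Muller codes and the Wang–Williams conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{RM}(n,d)$ be a Reed–Muller code of length $N=2^n$, dimension $m$, and rate bounded away from $0$ and $1$. We prove that, for some $\gamma>0$ and with high probability, $m-N^{1/2-\gamma}$ random coordinates are linearly independent and $m+N^{1/2-\gamma}$ random coordinates determine the codeword. Hence these codes attain the optimal scaling exponent and dispersion on the erasure channel. We deduce the remaining case of the 1991 conjecture of Wang and Williams: for odd $n$, asymptotically half of all Boolean functions have threshold degree $(n-1)/2$, and half have threshold degree $(n+1)/2$.

## 1. Introduction

Put $N=2^n$ and $m=\binom n{\le d}$. To $x\in\{0,1\}^n$ attach the vector $x^{\le d}=(\prod_{i\in I}x_i)_{|I|\le d}$. These vectors are the columns of a generator matrix of the Reed–Muller code $\mathrm{RM}(n,d)$. Two problems depend on how many randomly chosen columns are independent.

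**Threshold functions.** Let $T(n,d)$ count the Boolean functions that are signs of real polynomials of degree at most $d$. The classical hyperplane arrangement bound is
$$T(n,d)\le Q(n,d):=2\binom{N-1}{\le m-1}.\tag{1}$$
Baldi and Vershynin [BV] used a theorem on Reed–Muller codes [ASW] to prove $\log T\sim\log Q$ for fixed $d$. They recorded the conjecture $T\sim Q$, and noted that in the middle degree it would imply the conjecture of Wang and Williams [WW]. That conjecture says that a random Boolean function has threshold degree $n/2$ with probability tending to $1$ for even $n$, and each of the degrees $(n\pm1)/2$ with probability tending to $1/2$ for odd $n$.

O'Donnell and Servedio [OS] proved that the degree is $n/2+O(\sqrt{n\log n})$. Anthony [A1] recently proved that it is $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$, and left the equal split for odd $n$ open. He also proved $\log T\sim \log Q$ for all $d$ [A2], with relative error $O((\log n)/n)$ just below the middle degree. Xie [X] proved $T\sim Q$ for $d=1$.

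**Codes.** Kudekar et al. [K+] proved that Reed–Muller codes of constant rate achieve capacity on the erasure channel. As far as I know, all proved bounds on their gap to capacity are inverse powers of $\log N$; see [K+, PSZ, A1]. Hassani et al. [H+] showed that the block error transition has width $N^{-1/2+o(1)}$, but did not locate it to that accuracy. Even a polynomially small gap is still stated as a conjecture in [BLRS, Conjecture 14]. For results at low degree see [ASW, BHSS, L].

Our main theorem goes below the square-root scale. Order the cube uniformly at random, and let $S_k$ be the set of the first $k$ points. Let $k_-$ be the largest $k$ for which the vectors $x^{\le d}$, $x\in S_k$, are independent over $\mathbb F_2$. Let $k_+$ be the smallest $k$ for which they span $\mathbb F_2^m$. Thus $k_-\le m\le k_+$.

**Theorem 1.** For every $A>0$ there is $\gamma>0$ such that, for all large $n$ and $|d-n/2|\le A\sqrt n$,
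$$\mathbb E(k_+-k_-)\le N^{1/2-\gamma}.$$

**Corollary 2.** In the same range, the probability that $\mathrm{RM}(n,d)$ fails to recover from independent erasures of probability $p$ is
$$\mathbb P\big(\mathrm{Bin}(N,1-p)<m\big)+O(N^{-\gamma})$$
for some $\gamma=\gamma(A)>0$, uniformly in $p$.

The main term is a lower bound for every linear code of this length and dimension.

**Theorem 3.** There is an absolute constant $\gamma>0$ such that $0\le Q(n,d)-T(n,d)\le N^{-\gamma}2^N$ for all large $n$ and all $d$. Consequently the Wang–Williams conjecture holds in full, with error $O(N^{-\gamma})$, and $T\sim Q$ for all $d\ge (n-1)/2$. Moreover, if $|d-n/2|\le A\sqrt n$, then $\log Q-\log T\le N^{1/2-\gamma(A)}$ for some $\gamma(A)>0$.

We do not prove $T\sim Q$ for $d<(n-1)/2$.

**Method.** We add a little genuine noise to the erasure channel while keeping its capacity fixed. The entropy of the codeword given the output then grows, unless almost every bit is either nearly known or nearly unknown. In that case the code almost splits as a direct sum (Section 4), which Reed–Muller codes do not do. So partial decoding on the erasure channel would be amplified into a loss of capacity on a noisy channel. The existing estimates for noisy channels [RP, AS, PR] are too weak to exclude such a loss. We strengthen them in Sections 5–7 and carry out the amplification in Section 8.

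**Conventions.** Logarithms are binary, and $H_2$ is the binary entropy. We fix $A$, take $n$ large, and assume $|d-n/2|\le A\sqrt n$. The positive constants $C,\gamma$, and those implicit in $O(\cdot)$ and $\gtrsim$, depend only on $A$ and on explicitly fixed constants. They may change from line to line. We write $D(Y\|\nu\mid W)$ for the expected relative entropy, with respect to $\nu$, of the law of $Y$ given $W$. Here $\nu$ may depend on $W$.

## 2. Fibres and light words

Write $\Omega=\mathbb F_2^n$, $\mathcal C=\mathrm{RM}(n,d)$ and $R=m/N$. The rate $R$ is bounded away from $0$ and $1$.

The code $\mathrm{RM}(\ell,a)$ is affine invariant. Its rate is $R_{\ell,a}=\mathbb P(\mathrm{Bin}(\ell,\frac12)\le a)$, its dual is $\mathrm{RM}(\ell,\ell-a-1)$, and its minimum weight is $2^{\ell-a}$ for $0\le a\le \ell$. For $a<0$ it is the zero code. For $B\subseteq\mathbb F_2^\ell$, let $k_a(B)$ be the dimension of the space of its words supported in $B$, and put
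$$e_a(B)=R_{\ell,a}|B|-k_a(B).$$
Changing one point of $B$ changes $e_a(B)$ by at most $1$.

Split $\Omega$ into the cosets $V_u$, $u\in\{0,1\}^{n-\ell}$, of an $\ell$-dimensional subspace. Order these *fibres* by nondecreasing weight $|u|$. A word of $\mathcal C$ has the form $\sum_u z^uP_u$, where $z$ labels the fibre and $\deg P_u\le d-|u|$. On $V_u$ it equals $\sum_{v\subseteq u}P_v$. Hence
$$\text{the words vanishing on all fibres before }V_u\text{ restrict on }V_u\text{ exactly to }\mathrm{RM}(\ell,d-|u|).\tag{2}$$
It follows that $k_d(B)\le\sum_u k_{d-|u|}(B\cap V_u)$. Let $J\sim\mathrm{Bin}(n-\ell,\frac12)$. Averaging over translations gives, for arbitrary $n$ and $d$,
$$k_d(B)\le\sum_u\mathbb E_J\,k_{d-J}(B\cap V_u),\qquad e_d(B)\ge\sum_u\mathbb E_J\,e_{d-J}(B\cap V_u).\tag{3}$$

Taking $\ell=0$ shows that $e_a(B)\ge0$ always. Now take $\ell=1$. A fibre meeting $B$ once has $e_0=\frac12$, and $\mathbb P(J=d)\gtrsim n^{-1/2}$. Averaging over the direction of the fibres gives
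$$e_d(B)\gtrsim n^{-1/2}\,|B|\,(1-|B|/N).\tag{4}$$

The next lemma counts words by taking derivatives, an idea from [KLP].

**Lemma 4.** Fix $\varepsilon\in(0,1)$. For $w\le N^{1-\varepsilon}$, each of $\mathcal C$ and $\mathcal C^\perp$ has at most $2^{wN^{-\gamma}}$ words of weight at most $w$.

*Proof.* It suffices to treat $\mathcal C$ and $w\ge2^{n-d}$. By Hoeffding's inequality there is $\gamma_1\in(0,\varepsilon/4)$ such that $\mathbb P(\mathrm{Bin}(n',\frac12)\ge n-d-1)\le N^{-2\gamma_1}$ for all $n'\le(1-\varepsilon/2)n$. Put $n_0=\lceil\log(wN^{\gamma_1})\rceil$ and $a(t)=t-(n-d)$.

Let $t\ge n_0$ and $B\subseteq\mathbb F_2^t$ with $|B|\le w$. Some partition into $2^{n_0}$ fibres leaves at most $w^22^{-n_0}$ points of $B$ sharing a fibre. A point alone in its fibre contributes to (3), in degree $a(t)+1$, only if $n_0-J\ge n-d-1$. Therefore $k_{a(t)+1}(B)\le2wN^{-\gamma_1}$.

Now let $P\in\mathrm{RM}(t+1,a(t+1))$ have weight at most $w$. Choose a direction in which at most $w^22^{-t}\le wN^{-\gamma_1}$ lines lie entirely in its support. The derivative of $P$ in this direction is a word of $\mathrm{RM}(t,a(t))$ of weight at most $w$. The derivative and those lines determine the projection $B$ of the support. The restriction of $P$ to a transversal hyperplane is supported in $B$, and together with the derivative it determines $P$. So, given the derivative, $O(nwN^{-\gamma_1})$ bits describe $P$.

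Iterate down to $\mathrm{RM}(n_0,a(n_0))$, whose dimension is at most $2^{n_0}N^{-2\gamma_1}\le 2wN^{-\gamma_1}$. ∎

## 3. Channels

### Basic identities

A *channel* is a finitely supported symmetric probability measure $\lambda$ on $[-1,1]$. On input $\xi=\pm1$ it outputs $y$ with probability $(1+\xi y)\lambda(y)$. Its capacity is $c=\operatorname{cap}\lambda=\int\psi\,d\lambda$, where
$$\psi(t)=1-H_2\Big(\frac{1+t}2\Big)=\frac1{\ln2}\sum_{k\ge1}\frac{t^{2k}}{2k(2k-1)}.$$
The erasure channels are those supported on $\{0,\pm1\}$.

Let $X$ be a uniform word of $\mathcal C$, written in signs. The output is $Y_x=X_x\tau_x$, where the $\tau_x$ are i.i.d. with law $(1+y)\lambda(y)$. Let $Y_{\sim x}$ be $Y$ with coordinate $x$ omitted, and let $f$ be the density of $Y$ with respect to $\lambda^\Omega$. Define
$$b_x=\mathbb E[X_x\mid Y_{\sim x}],\qquad \mu_x=X_xb_x,\qquad q=\mathbb Eb_x^2=\mathbb E\mu_x,\qquad \delta=\mathbb E\,b_x^2(1-b_x^2),$$
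$$\Phi=-\log\mathbb P(X\mid Y),\qquad \Psi=\log f(Y),\qquad Z=\sum_x\log(1+\tau_x).$$
By linearity of the code, $\mu_x$, $\Phi$ and $\Psi$ are functions of $\tau$ alone. Put $G=H(X\mid Y)/N$ and $g=G-(R-c)_+$. Bayes' formula gives
$$\Phi-\Psi=m-Z,\qquad Ng=\min(\mathbb E\Phi,\mathbb E\Psi)\ge0.\tag{5}$$

Given $Y_{\sim x}$, the output $Y_x$ has law $(1+b_xy)\lambda(y)$. Hence
$$H(X\mid Y_{\sim x})-H(X\mid Y)=\mathbb E\!\int\big(\psi(y)-\psi(b_xy)\big)d\lambda(y)=c\,\big(1-\mathbb E\phi(b_x)\big),\tag{6}$$
where $\phi(b)=\phi_\lambda(b)=c^{-1}\int\psi(by)\,d\lambda(y)$ is the *profile* of the channel. Formula (6) remains valid when different coordinates use different channels, and it is linear in the channel at $x$. So along a segment of channels,
$$\dot G=-\mathbb E\int\big(\psi(y)-\psi(b_xy)\big)\,d\dot\lambda(y).$$
In particular, *at equal capacity, a pointwise smaller profile gives a smaller $G$.*

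Every profile is an average of the functions $\phi_t(b)=\psi(tb)/\psi(t)=\sum_kp_k(t)b^{2k}$, $0<t\le 1$. The probability weights $p_k(t)\propto t^{2k}/(k(2k-1))$ increase stochastically with $t$. Their mean is $O(\log\frac2{1-t})$, and $p_1(t)\ge\frac12$ is strictly decreasing. Summation by parts gives, for $t<t'$,
$$\begin{gathered}\phi_t-\phi_{t'}\ge\big(p_1(t)-p_1(t')\big)\,b^2(1-b^2),\qquad \tfrac12b^2\le\phi_t\le b^2,\\ b^2-\phi_t\le C\log\tfrac2{1-t}\cdot b^2(1-b^2).\end{gathered}\tag{7}$$

### The family of channels

Let $\sigma_0$ be a sufficiently small constant, let $0<\sigma\le\sigma_0$, and let $M\ge2$ be an integer. Let $\alpha$ be uniform on $\{\pm(1-\sigma)\}$, and let $\beta$ be uniform on the grid $\{(1-\sigma)i/M:|i|\le M\}$. For $\sigma\le s\le2\sigma$ and $0\le c\le(1+R)/2$, define
$$\lambda_{c,s}=\frac{c(1-s)}{\operatorname{cap}\alpha}\,\alpha+\frac{cs}{\operatorname{cap}\beta}\,\beta+(\text{the remaining mass at }0).$$
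The remaining mass is $\gtrsim1$. This channel has capacity $c$, and its profile $\phi=(1-s)\phi_\alpha+s\phi_\beta$ does not depend on $c$. By (7), $\phi_\beta-\phi_\alpha\gtrsim b^2(1-b^2)$. Therefore
$$\partial_cG=-\big(1-\mathbb E\phi(b_x)\big),\qquad \partial_sG=c\,\mathbb E(\phi_\beta-\phi_\alpha)(b_x)\gtrsim c\,\delta.\tag{8}$$
Unless stated otherwise we use these channels, and regard $g,q,\delta$ as functions of $c$.

Lowering $c$ amounts to erasing outputs, so $q$ and $\mathbb E\phi(b_x)$ are nondecreasing in $c$. Thus $g$ is convex on each side of $R$ and decreases away from $R$. Put $h=1-q$ for $c>R$, and $h=q$ for $c<R$. Then
$$h/2\le|g'|\le1,\qquad h(c)\le\frac{2g(c')}{|c-c'|}\quad\text{for $c'$ between $R$ and $c$.}\tag{9}$$

**Lemma 5.**

(a) At equal capacity, $g$ for any channel with parameter $\sigma'\le\sigma^2$ is at most $g$ for any channel with parameter $\sigma$. The erasure channel has the smallest $g$ of all.

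(b) Given $\sigma$, $M$, $0<\zeta<\frac12$ and $w=o(1)$, there is $s\in[\sigma,2\sigma]$ with
$$\int_{R-w}^{R+w}\delta\,dc\le C\sigma^{-1}\log(1/\zeta)\,\big(w\,g(R)+\zeta\big).$$

*Proof.* (a) By (7), the first profile is at most $\phi_{1-\sigma}+C\sigma'\log(1/\sigma)\,b^2(1-b^2)$, and the second is at least $\phi_{1-\sigma}+\gamma\sigma\, b^2(1-b^2)$. The erasure channel has the smallest profile, $\phi_1$.

(b) Apply the mean value theorem to $s\mapsto\log(\zeta+\int_{R-w}^{R+w}g\,dc)$ and use (8). ∎

### Starting estimates

The following lemma is a form of the nesting argument of Reeves–Pfister and Abbe–Sandon [RP, AS, PR].

**Lemma 6.** Fix any channel and any degree, and let $q_t$ be the value of $q$ for the Reed–Muller code in $t$ variables. Then $q_t(1-q_{t-1})\ge2q_{t-1}(1-q_t)$. That is, the odds $q_t/(1-q_t)$ at least double at each step.

*Proof.* Let $\mu=\mu_0$, and let $\mu'$ be its analogue computed only from the outputs on a linear hyperplane $\mathcal H$. Their variances are $q_t(1-q_t)$ and $q_{t-1}(1-q_{t-1})$. By the tower property their covariance is $q_{t-1}(1-q_t)$.

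A nonempty set of nonzero points lies in a random hyperplane with probability at most $\frac12$. The Efron–Stein decomposition and the $\mathrm{GL}_t$-invariance of $\mu$ therefore give $\operatorname{Var}\mathbb E[\mu\mid\tau_{\mathcal H}]\le\frac12\operatorname{Var}\mu$. Now apply Cauchy–Schwarz to $\mathbb E[\mu\mid\tau_{\mathcal H}]$ and $\mu'$. ∎

**Lemma 7.** $g(R\pm n^{-1/3})\le\exp(-n^{1/8})$.

*Proof.* For a Reed–Muller code of rate $R'$, the chain rule and (6) give $c(1-q)\le R'$. Also
$$R'-c\le G\le H(X_x\mid Y_{\sim x})\le\sqrt{1-q}.$$
Let $j=\lceil n^{1/7}\rceil$, so that $R_{n\pm j,d}=R+o(n^{-1/3})$.

At $c=R+n^{-1/3}$ we get $q_{n-j}\ge1/n$. Lemma 6 gives $1-q_n\le n2^{-j}$, and $g\le\sqrt{1-q_n}$.

At $c=R-n^{-1/3}$ we get $1-q_{n+j}\ge1/n$. Lemma 6 gives $q_n\le n2^{-j}$, and $g=\int_0^c\mathbb E\phi(b_x)\,dc'\le q_n$. ∎

From now on,
$$\ell=\lfloor n/2000\rfloor,\qquad K=2^\ell,\qquad a=d-J\ \text{ with }J\sim\mathrm{Bin}(n-\ell,\tfrac12),$$
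and $V$ is an $\ell$-dimensional subspace. Let $B_\theta\subseteq V$ contain each point independently with probability $\theta$. Let $u_a(\theta)$ be the probability that some word of $\mathrm{RM}(\ell,a)$ supported in $B_\theta\cup\{0\}$ is nonzero at $0$. Then $u_a$ is increasing, $\frac d{d\theta}\mathbb Ek_a(B_\theta)=Ku_a(\theta)$, and $u_a(\theta)$ equals $1-q$ for this code on the channel with erasure probability $\theta$.

**Lemma 8.** We always have $(1-R_{\ell,a})\,u_a(\theta)\le\theta$. Moreover, for each $\theta$, except with probability $O(\theta^\gamma+N^{-\gamma})$ over $J$, both $u_a(\theta)$ and $u_{\ell-a-1}(\theta)$ are at most $\theta^4+N^{-\gamma}$.

*Proof.* Add to $B_\theta$ every point $x$ at which some word supported in $B_\theta\cup\{x\}$ is nonzero. The resulting set $\bar B$ has expected size at least $Ku_a(\theta)$. Since $e_a\ge0$,
$$(1-R_{\ell,a})|\bar B|\le|\bar B|-k_a(\bar B)\le|B_\theta|.$$
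This proves the first claim.

Let $\gamma_0$ be a small constant. By monotonicity we may assume $\theta\ge2^{-\gamma_0^2\ell/16}$, and we may assume that $\theta$ is small. Put $j=\lceil\gamma_0\sqrt{\ell\log(1/\theta)}\rceil\ge4\log(1/\theta)$. By Hoeffding's inequality, $|a-\ell/2|\le j$ except with probability $O(\theta^\gamma)$. For such $a$, the standard lower bound on binomial tails gives $1-R_{\ell-j,a}\ge\gamma e^{-Cj^2/\ell}\ge2\theta$. The first claim, applied in $\ell-j$ variables, gives $q_{\ell-j}\ge\frac12$. Lemma 6 then gives $u_a(\theta)\le2^{-j}\le\theta^4$. The dual degree is handled identically. ∎

## 4. If $\delta$ is small, the code almost splits

**Proposition 9.** Let $0<\zeta<\frac12$, $j=\lceil12\sigma^{-1}\log(1/\zeta)\rceil$, $M=\lceil j/\sigma\rceil$ and $c\ge R/2$. Then the set $U=\{x:|b_x|\le\frac12\}$ satisfies
$$\mathbb E\,e_d(U)\le M^C(\delta+\zeta)N.$$

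*Proof.* Call a quantity *small* if it is at most $M^C(\delta+\zeta)N$. Since $\log(1/\zeta)\le M$, a random subset of $\Omega$ with small expected size has small entropy.

Let $F=\Omega\setminus U$. Put $\Xi_x=0$ on $U$ and $\Xi_x=\operatorname{sgn}b_x$ on $F$. Both $b_x^2$ on $U$ and $1-|b_x|$ on $F$ are at most $4b_x^2(1-b_x^2)$. Let $\mathbf X=(X^1,\dots,X^j)$ be independent samples from the law of $X$ given $Y$, and write $\mathbf X_x=(X_x^1,\dots,X_x^j)$.

*Step 1: $H(\Xi\mid\mathbf X)$ is small.* Guess that $\Xi_x$ is the common value of the $X^i_x$ if they all agree, and $0$ otherwise. On $F$ the guess fails with probability at most $j(1-|b_x|)$. On $U$ each sign has posterior probability at least $\sigma/6$, so the guess fails with probability at most $2(1-\sigma/6)^j\le\zeta$.

*Step 2: the law of one output given the samples.* The joint law of $(\mathbf X,Y)$ is proportional to $\mathbb P(Y)^{1-j}\prod_i\mathbb P(Y\mid X^i)$. So, given $(\mathbf X,Y_{\sim x})$, the law of $Y_x$ is proportional to
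$$\lambda(y)\,(1+b_xy)^{1-j}\prod_i(1+yX_x^i).\tag{10}$$
Define $\pi(y,\boldsymbol\xi)=\lambda(y)\prod_i\frac{1+y\xi_i}2$ for $\boldsymbol\xi\in\{\pm1\}^j$. Let $\kappa_x=\pi(\cdot\mid\mathbf X_x)$ if $\Xi_x=0$, and let $\kappa_x=(1+\Xi_xy)\lambda$ otherwise.

Two laws whose log-likelihood ratio has oscillation $t$ have relative entropy $O(\min(t,t^2))$. Hence the relative entropy of (10) with respect to $\kappa_x$ is:

- $O(j^2b_x^2)$ on $U$;
- $O(j(1-|b_x|)/\sigma)$ on $F$, when the guess of Step 1 is correct;
- $O(\log M)$ on $F$ in any case.

Put $\Pi_x=(\Xi,Y_{<x})$ for a fixed order on $\Omega$. We have
$$\sum_xH(Y_x\mid\mathbf X_x,\Pi_x)\ge H(Y\mid\mathbf X,\Xi)\ge\sum_xH(Y_x\mid\mathbf X,Y_{\sim x})-H(\Xi\mid\mathbf X).$$
Subtracting from $-\sum_x\mathbb E\log\kappa_x(Y_x)$ shows that
$$\sum_xD(Y_x\|\kappa_x\mid\mathbf X_x,\Pi_x)\quad\text{is small.}\tag{11}$$

*Step 3: removing the samples.* We use a quantitative form of the double Markov lemma of information theory. For any law $\nu$ of a pair $(y,\boldsymbol\xi)$ with $y$ in the grid,
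$$D(y\|\lambda)\le M^C\Big[D\big(y\,\|\,\pi(\cdot\mid\boldsymbol\xi)\mid\boldsymbol\xi\big)+D\big(\boldsymbol\xi\,\|\,\pi(\cdot\mid y)\mid y\big)\Big].\tag{12}$$

To prove this, let $r(y,\boldsymbol\xi)$, $r_1(y)$ and $r_2(\boldsymbol\xi)$ be the square roots of the densities of $\nu$ and its marginals with respect to $\pi$ and its marginals. Relative entropy dominates squared Hellinger distance. So the bracket is at least
$$\mathbb E_\pi(r-r_2)^2+\mathbb E_\pi(r-r_1)^2\ge\tfrac12\mathbb E_\pi(r_1-r_2)^2.$$
Every grid point has $\lambda$-mass at least $M^{-C}$. Adjacent grid points $y,y'$ satisfy $\pi(\boldsymbol\xi\mid y)/\pi(\boldsymbol\xi\mid y')\le(1+\frac1{M\sigma})^j\le3$. Comparing both $r_1(y)$ and $r_1(y')$ with $r_2$ gives
$$(r_1(y)-r_1(y'))^2\le M^C\,\mathbb E_\pi(r_1-r_2)^2.$$
Summing along the grid gives a bound of the same form for $(\max r_1-\min r_1)^2$. Since $\mathbb E_\lambda r_1^2=1$, we have $\mathbb E_\lambda(r_1^2-1)^2\le4(\max r_1-\min r_1)^2$. This bounds the $\chi^2$-divergence and proves (12).

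When $\Xi_x=0$, apply (12) to the law of $(Y_x,\mathbf X_x)$ given $\Pi_x$. The first term is controlled by (11). Given $Y$, the law of $\mathbf X_x$ has relative entropy $O(jb_x^2)$ with respect to $\pi(\cdot\mid Y_x)$, and by convexity this controls the second term. When $\Xi_x\ne0$, apply convexity directly to (11). We conclude that
$$\Sigma:=\sum_xD\big(Y_x\,\|\,(1+\Xi_xy)\lambda\mid\Pi_x\big)\quad\text{is small.}$$

*Step 4: counting information.* By the chain rule and (5),
$$I(\Xi;Y)=\Sigma+\sum_x\mathbb E\log(1+\Xi_xY_x)-\mathbb E\Psi\le\Sigma+c\,\mathbb E|F|-N(c-R)_+\le\Sigma+R\,\mathbb E|F|.$$
Here we used $\int(1+|b_x|y)\log(1+y)\,d\lambda\le c$.

The set $F$ is a function of $\tau$, so it is independent of $X$. Thus
$$I(\Xi;Y)\ge I(\Xi;X)\ge H(X_F\mid F)-H(X_F\mid\Xi)=m-\mathbb Ek_d(U)-H(X_F\mid\Xi).$$
The last entropy is small, because $\{x\in F:X_x\ne\Xi_x\}$ has small expected size. Finally, $m-k_d(U)-R|F|=e_d(U)$. ∎

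## 5. Local independence

In this section $\sigma=\sigma_0$ and $M\le n$. Call $c\ge R/2$ *regular* if $|q(c')-q(c)|\le K|c'-c|$ for all $c'$. Since $q$ is monotone, the Hardy–Littlewood maximal inequality shows that the irregular $c\ge R/2$ have measure $O(1/K)$. Fix a regular $c$.

Let $b_x^B$ and $\mu_x^B$ be computed with the outputs on $B$ erased. If $B$ contains each point independently with probability $\varepsilon$, then
$$\mathbb E(\mu_x-\mu_x^B)^2=q(c)-q((1-\varepsilon)c)\le K\varepsilon.\tag{13}$$

Define
$$L(\mu)=\frac1c\int(1+y)\log\frac{1+y}{1+\mu y}\,d\lambda(y)\ge0.$$
The functions $L$ and $\phi$ are $O(1)$-Lipschitz. We have $L(\mu)\ge1$ for $\mu\le0$, and $\mathbb E[L(\mu_x)\mid Y_{\sim x}]=1-\phi(b_x)$. Let $W_x$ stand for either $L(\mu_x)$ or $\phi(b_x)$.

**Lemma 10.** If a random vector $v\in[0,1]^\Omega$ satisfies $I(v;X,Y)\le\eta N$ with $0<\eta\le1$, then
$$\Big|\mathbb E\sum_xv_x(W_x-\mathbb EW_x)\Big|\le CK^{1/2}\eta^{1/6}N.$$

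*Proof.* First fix $B\subseteq\Omega$. Let $B_v$ contain each $x\in B$ with probability $v_x$, independently. Let $Y'$ be a second output of $X$ with fresh noise. Consider
$$\mathcal I=I(X;Y'_{B_v}\mid Y_{B^c},v,B_v).$$
Using $\prod_{x\in B_v}(1+b_x^By)\lambda$ as a reference law for $Y'_{B_v}$ gives $\mathcal I\le c\,\mathbb E\sum_{x\in B}v_xL(\mu_x^B)$.

For deterministic $v$, let $\Phi_v(\tau)$ be the conditional expectation, given $\tau$, of $-\log\mathbb P(X\mid Y_{B^c},Y'_{B_v},B_v)$. Gibbs' inequality gives
$$\mathcal I\ge H(X\mid Y_{B^c})-\eta N-\mathbb E\Phi_v(\tau).$$
Changing one $\tau_x$ changes $\Phi_v$ by $O(1)$. Let $v'$ be a copy of $v$ independent of everything else. McDiarmid's exponential moment bound and the Donsker–Varadhan inequality give $\mathbb E\Phi_v(\tau)\le\mathbb E\Phi_{v'}(\tau)+C\sqrt\eta N$.

The difference $H(X\mid Y_{B^c})-\mathbb E\Phi_{v'}(\tau)$ is the information gained from the outputs on $B_{v'}$. By the chain rule, each of them contributes at least the quantity (6), which equals $c\,\mathbb EL(\mu_x)$. Therefore
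$$\mathbb E\sum_{x\in B}v_x\big(L(\mu_x^B)-\mathbb EL(\mu_x)\big)\ge-C\sqrt\eta N.\tag{14}$$
We may also apply (14) to a vector resampled from the law of $v$ given $Y_{B^c}$. Conditioning on $Y_{B^c}$ then shows that (14) holds for $v$ with $1-\phi(b_x^B)$ in place of $L(\mu_x^B)$.

Now average over a random $B$ of density $\varepsilon=\eta^{1/3}$, noting that $\mu_x^B$ does not depend on whether $x\in B$. Divide by $\varepsilon$ and use (13). This gives a one-sided bound with error $C(\sqrt\eta/\varepsilon+\sqrt{K\varepsilon})N$. Replacing $v$ by $1-v$ gives the other side. ∎

**Proposition 11.** Let $\varphi:[-1,1]\to[0,1]$ be $O(1)$-Lipschitz, and suppose $\varphi(\mu_x)\le a_0+a_1W_x$ with $|a_1|\le K^{1/2}$. Put $\theta=\min(1,a_0+a_1\mathbb EW_x)$. Given $\tau$, let $\hat B$ contain each $x$ independently with probability $\varphi(\mu_x)$. Then every increasing function $F:2^V\to[0,K]$ satisfies
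$$\mathbb EF(\hat B\cap V)\le\mathbb EF(B_\theta)+1/K.$$

*Proof.* Assume $\theta<1$. Write $p(\tau)=(\varphi(\mu_x))_x$ and $\|z\|=N^{-1}\sum_x|z_x|$. By symmetry we may move $V$ by a uniformly random invertible affine map. Let $x_1,\dots,x_K$ be the images of its points. Any three of them form a uniform triple of distinct points.

In the multilinear extension of $F/K$, replace the arguments $p_{x_i}$ by $\theta$ one at a time. The $i$th replacement lowers the expectation by
$$\mathbb E\big[(p_{x_i}-\theta)F_i(p_{x_1},\dots,p_{x_{i-1}})\big],$$
where $F_i$ is multilinear with values in $[0,1]$. For a fixed vector $p$, define
$$\mathcal D(p)_x=\mathbb E\big[F_i(p_{x_1},\dots,p_{x_{i-1}})\mid x_i=x\big].$$
It suffices to show that $N^{-1}\mathbb E\sum_x\mathcal D(p)_x(p_x-\theta)\le K^{-3}$. Since $K\le N^{1/2000}$, this follows from Lemma 10 once we construct $v\in[0,1]^\Omega$ with
$$\mathbb E\|\mathcal D(p(\tau))-v\|\le CnK^3N^{-1/50},\qquad I(v;X,Y)\le CnKN^{49/50}.\tag{15}$$

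*A short message describing a small change.* Put $\varepsilon=N^{-1/10}$. Obtain $\tau'$ from $\tau$ by resampling each coordinate with probability $\varepsilon$, and put $\Delta=p(\tau)-p(\tau')$. By (13) and Markov's inequality,
$$\mathbb P(\|\Delta\|>\varepsilon^{2/5})\le CK\varepsilon^{1/5}.$$

Expand $\mathcal D(p(\tau))$ to second order around $p(\tau')$. By the uniformity of triples:

- the first partial derivatives of $\mathcal D(p)_x$ are $O(K/N)$;
- the second partial derivatives are $O(K^2/N^2)$;
- the remainder has norm $O(K^3\|\Delta\|^3)$.

Thus the linear and quadratic terms together are an average, over pairs of points, of quantities of size $O(K^2)$. Sampling $\lceil\sqrt N\rceil$ pairs estimates them with expected error $O(K^2N^{-1/4})$ in norm. Fix a choice of pairs achieving this.

Define a message $\mathsf s$ as follows. If $\|\Delta\|\le\varepsilon^{2/5}$, it lists the values of $\Delta$ at the sampled points to accuracy $1/N$. Otherwise it lists the resampled coordinates and their old values. Then
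$$H(\mathsf s)\le Cn\big(\sqrt N+K\varepsilon^{6/5}N\big)\le CnK\varepsilon^{6/5}N.$$
The pair $(\tau',\mathsf s)$ determines an estimate of $\mathcal D(p(\tau))$ with expected error $O(K^3\varepsilon^{6/5})$.

*Forgetting the noise.* Define a stationary Markov chain with $\tau^0=\tau$, independently of $X$. From $\tau^t$, generate $(\tau',\mathsf s)$ as above, and draw $\tau^{t+1}$ from the conditional law of $\tau$ given this pair. Consecutive states share the same estimate, so
$$\mathbb E\|\mathcal D(p(\tau^{t+1}))-\mathcal D(p(\tau^t))\|\le CK^3\varepsilon^{6/5}.$$
The coordinates of $\tau^t$ are independent, so Shearer's inequality gives
$$I(\tau^0;\tau^{t+1})\le I(\tau^0;\tau')+H(\mathsf s)\le(1-\varepsilon)I(\tau^0;\tau^t)+H(\mathsf s).$$
For $t=\lceil n/\varepsilon\rceil$ we get $I(\tau^0;\tau^t)\le1+H(\mathsf s)/\varepsilon$. Hence $v=\mathcal D(p(\tau^t))$ satisfies (15). ∎

## 6. The two ends of the transition

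**Lemma 12.** If $\sigma=\sigma_0$, $M\le n$ and $c\ne R$ is regular, then $g\le Cn\,h^{1+\gamma}+N^{-\gamma}$.

*Proof.* We have $g\le H(X_x\mid Y)\le H_2(h/2)$ for $c>R$, and $g\le h$ for $c<R$. So we may assume that $h$ is at least $1/K$ and less than a small constant.

*Case $c>R$.* By (2), knowing $X$ on the earlier fibres determines $X_{V_u}$ modulo $\mathrm{RM}(\ell,d-|u|)$. The chain rule and translation invariance give
$$g\le K^{-1}\,\mathbb E_J\,H\big(X_V\mid Y,\ X_V\bmod\mathrm{RM}(\ell,a)\big).\tag{16}$$

Guess $X_x=\operatorname{sgn}b_x$, and let $\mathcal E\subseteq V$ be the set of errors. The conditioning in (16) determines the coset of $\mathcal E$. List that coset in order of weight. The position of $\mathcal E$ in the list is at most $2^{F(\mathcal E)}$, where
$$F(B)=\log\#\{P\in\mathrm{RM}(\ell,a):|B\cap\operatorname{supp}P|\ge\tfrac12|\operatorname{supp}P|\}.$$
A variable $\mathsf r\in\{1,\dots,2^K\}$ has entropy at most $\mathbb E\log\mathsf r+\log(1+K)$. So the entropy in (16) is at most $\mathbb EF(\mathcal E)+\log(1+K)$.

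Apply Proposition 11 with $\varphi=\min(1,L)$. Then $\mathcal E\subseteq\hat B$ and $\theta=1-\mathbb E\phi(b_x)=O(h)$. With $\rho=2\sqrt\theta$, Jensen's inequality gives
$$\mathbb EF(B_\theta)\le\log\sum_P\rho^{|\operatorname{supp}P|}=\log\mathbb E\,2^{k_a(B_\rho)}\le2\rho Ku_a(2\rho).$$
For the last inequality, tilt the law of $B_\rho$ by $2^{k_a}$. All conditional inclusion probabilities are then at most $2\rho$, so the tilted set is dominated by $B_{2\rho}$. It follows that $\frac d{d\rho}\ln\mathbb E2^{k_a(B_\rho)}\le Ku_a(2\rho)$.

Now use Lemma 8. For the exceptional values of $J$, bound the entropy in (16) by $KH_2(h/2)\le CKnh$. This proves the first case.

*Case $c<R$.* Here $Ng=D(Y\|\lambda^\Omega)$. By (2), the law of $Y_{V_u}$ given the earlier fibres is invariant under multiplication by words of $\mathrm{RM}(\ell,d-|u|)$. Let $\xi$ be an independent uniform word of $\mathrm{RM}(\ell,a)$. The chain rule and convexity give
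$$g\le K^{-1}\,\mathbb E_J\,D(\xi Y_V\|\lambda^V\mid Y_{V^c}).\tag{17}$$

Letting $\varepsilon\to0$ in (13) and using double transitivity gives $\mathbb E(b_z-b_z^{\{x\}})^2\le K/(N-1)$. Round $(b_z)_{z\in V}$ to a randomly shifted grid of mesh $N^{-1/10}$, clip to $[-1,1]$, and call the result $\Xi$. We condition on the shift throughout. For each $x$, the vector $\Xi$ can be guessed from $Y_{\sim x}$ with error probability $O(K^{3/2}N^{-2/5})$. By Fano's inequality, $H(\Xi\mid Y_{\sim x})\le N^{-1/3}$. Hence
$$H(Y_V\mid Y_{V^c},\Xi)\ge\sum_{x\in V}H(Y_x\mid Y_{\sim x},\Xi)\ge\sum_{x\in V}H(Y_x\mid Y_{\sim x})-KN^{-1/3}.$$
Since $Y_x$ has law $(1+b_xy)\lambda$ given $Y_{\sim x}$, it follows that
$$D\Big(Y_V\,\Big\|\,\prod_{x\in V}(1+\Xi_xy)\lambda\ \Big|\ Y_{V^c},\Xi\Big)\le CKN^{-1/10}.$$

By convexity we may condition on $\Xi$ as well in (17). A change of size $t$ in total variation alters a relative entropy with respect to $\lambda^V$ by $O(Knt+\sqrt t)$. By Pinsker's inequality, we may therefore replace the conditional law of $Y_V$ by $\prod_{x\in V}(1+b_xy)\lambda$, at an expected cost below $1/K$.

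This product is the output law for an input that equals $\operatorname{sgn}b_x$ on $\hat B$ and is uniform elsewhere, where $\hat B$ is defined by $\varphi(\mu)=|\mu|$. After multiplication by $\xi$, and given $\hat B$, that input is uniform on an affine space of codimension $k_{\ell-a-1}(\hat B\cap V)$. By convexity and data processing, the relative entropy in (17) is at most $\mathbb Ek_{\ell-a-1}(\hat B\cap V)+1/K$.

Since $|b|\le\sqrt h/2+\phi(b)/\sqrt h$, Proposition 11 applies with $\theta\le2\sqrt h$. It bounds the last expression by $Ku_{\ell-a-1}(\theta)+2/K$. Use Lemma 8 again. For the exceptional $J$, bound the relative entropy in (17) by $\sum_{x\in V}D(Y_x\|\lambda\mid Y_{\sim x})\le Kh$. ∎

**Lemma 13.** Fix $\varepsilon>0$. If $\sigma\ge1/n$, $c\neq R$ and $h\le N^{-\varepsilon}$, then $g\le N^{-\gamma}h+N^{-2/3}$.

*Proof.* By Lemma 4, each of $\mathcal C$ and $\mathcal C^\perp$ has at most $\mathcal N=2^{8hN^{1-\gamma}}$ words of weight at most $8Nh$. We first show that $\Phi$ (if $c>R$) or $\Psi$ (if $c<R$) is at most $\log\mathcal N+2$ with probability at least $\frac12$.

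Let $c>R$. The guess $\operatorname{sgn}b_x$ errs with probability at most $h/2$. So with probability at least $\frac34$, the word $X$ lies in a ball of radius $2Nh$ determined by $Y$. This ball contains at most $\mathcal N$ codewords. Those of posterior probability below $1/(4\mathcal N)$ have total posterior mass at most $\frac14$. The claim follows.

Let $c<R$. We use an uncertainty argument in the style of [DS]. For fixed magnitudes $|Y_x|$, the function $f$ is a $\mathcal C$-invariant probability density on the cube of signs. So $\sqrt f$ has $L^2$ norm one and Fourier support in $\mathcal C^\perp$. As a function of $y_x$, the density $f$ is proportional to $1+b_xy_x$. Also $(\sqrt{1+t}-\sqrt{1-t})^2/4\le t^2/2$. Hence the total influence of $\sqrt f$, averaged over the magnitudes, is at most $Nh/2$.

The part $f_2$ of $\sqrt f$ of degree above $8Nh$ therefore has mean square at most $\frac1{16}$. The remaining part is bounded by $\sqrt{\mathcal N}$, by Cauchy–Schwarz. Where $f\ge4\mathcal N$ we thus have $f\le4f_2^2$. So $\mathbb P(f(Y)\ge4\mathcal N)\le\frac14$, which proves the claim.

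Deleting the output at $x$ changes $\Phi$ by $\log\frac{1+\mu_x\tau_x}{1+\tau_x}=O(n(1-\mu_x))$, and changes $\Psi$ by $\log(1+\mu_x\tau_x)=O(n|\mu_x|)$. We have $\mathbb E(1-\mu_x)^2=1-q$ and $\mathbb E\mu_x^2=q$. By the Efron–Stein inequality, the relevant variance is $O(n^2Nh)$. Consequently
$$Ng\le\log\mathcal N+2+Cn\sqrt{Nh}.$$
Finally, $n\sqrt{Nh}\le N^{3/4}h+n^2N^{1/4}$. ∎

## 7. A window narrower than any power of $1/n$

**Proposition 14.** Fix $\kappa\ge1$. There are $M$ and $s$ such that the channels with $\sigma=\sigma_0$ satisfy $g(R\pm n^{-\kappa})\le2N^{-2/3}$.

*Proof.* Let $\zeta=n^{-\kappa'}$, where $\kappa'$ is a large constant. Take $M=O(\log n)$ as in Proposition 9.

For regular $c$, apply Proposition 11 with $\varphi=1-\phi$, $\theta=1-\mathbb E\phi(b_x)$ and $F=k_a$. Together with (3), this gives
$$N^{-1}\mathbb Ee_d(\hat B)\ge K^{-1}\,\mathbb E_J\mathbb Ee_a(B_\theta)-K^{-2}.$$
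The function $t\mapsto\mathbb Ee_a(B_t)$ is nonnegative and concave. By the first part of Lemma 8, at $t=R_{\ell,a}(1-R_{\ell,a})$ it is at least $KR_{\ell,a}t/2$. With probability $\gtrsim1$ we have $|a-\ell/2|\le\sqrt\ell$, and then $\mathbb Ee_a(B_\theta)\gtrsim K\theta(1-\theta)$ by concavity.

By (7), $\theta(1-\theta)\ge q(1-q)/2$ and $\mathbb E|\hat B\,\triangle\,U|=O(\delta N)$. Proposition 9 now yields
$$q(1-q)\le(\log n)^C(\delta+\zeta)\qquad\text{for regular }c.\tag{18}$$

Put $w=n^{-1/3}$. Integrate (8) over $[R-w,R]$ if $q(R)\le\frac12$, and over $[R,R+w]$ otherwise. In both cases,
$$g(R)\le g(R-w)+g(R+w)+C\int_{R-w}^{R+w}q(1-q)\,dc.$$
Choose $s$ by Lemma 5(b). The irregular $c$ have measure $O(1/K)$, so Lemma 7 and (18) give
$$g(R)\le(\log n)^C\big(n^{-1/3}g(R)+\zeta\big).$$
Hence $g(R)\le(\log n)^C\zeta$.

Now put $t=n^{-\kappa}/4$. By (9), $h\le n^{\kappa+1-\kappa'}$ when $|c-R|\ge t$. If $\kappa'$ is large enough, Lemma 12 gives
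$$g-N^{-\gamma}\le tn^{-2}|g'|$$
at every regular such $c$. Integrate this over $t\le|c-R|\le2t$, using the monotonicity of $g$ on the irregular set. We get $g(R\pm2t)\le2N^{-\gamma}$.

By (9), $h\le N^{-\gamma/2}$ when $|c-R|\ge3t$. There Lemma 13 gives $g-N^{-2/3}\le N^{-\gamma'}|g'|$ for some constant $\gamma'>0$. One more integration gives $g(R\pm4t)\le2N^{-2/3}$. ∎

## 8. Below the square-root scale

**Proposition 15.** There is a constant $\kappa\ge100$ with the following property. Let $\sigma\le1/n$ and $w=\sigma^\kappa\ge N^{-1/10}$. Take $M$ as in Proposition 9 with $\zeta=1/N$. Suppose that $g(R\pm w)\le2N^{-2/3}$ for every $s$. Then for some $s$, at $c=R$,
$$\mathbb E\Phi\le\mathbb E(m-Z)_++\sigma\sqrt N=O(\sqrt N).$$

*Proof.* *Step 1: partial decoding is rare.* Put $\bar q=N^{-1}\sum_xb_x^2$ and $\omega(c)=\mathbb E\,\bar q(1-\bar q)$. We have $\mathbb E\big|1-\bar q-|U|/N\big|\le4\delta$ and $M\le\sigma^{-4}$. So (4) and Proposition 9 give $\omega\le\sigma^{-C}(\delta+1/N)$.

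By Lemma 5(b), there are $s$ and a constant $\kappa_1$, independent of $\kappa$, such that
$$\int_{R-w}^{R+w}\omega\,dc\le\sigma^{-\kappa_1}\big(wg(R)+1/N\big).$$
Take $\kappa=\kappa_1+100$ and put $\Lambda=Ng(R)+\sqrt N$. Then
$$N\int_{R-w}^{R+w}\omega\,dc\le\sigma^{10}\Lambda.\tag{19}$$
Since $|g'|\le1$, we have $\Lambda\le2Nw$. So there is $c_*\in[R,R+\sigma^2\Lambda/N]\subseteq[R,R+w]$ with $\omega(c_*)\le\sigma^8$.

*Step 2: revealing the outputs one at a time.* Write $\lambda_{c,s}=(c/\rho)\bar\lambda+(\text{mass at }0)$, where $\bar\lambda$ is a mixture of $\alpha$ and $\beta$ with capacity $\rho$. Give each coordinate an independent arrival time, uniform in $[0,\rho]$. At that time, reveal its output through $\bar\lambda$. At time $c$ the channel is $\lambda_{c,s}$.

Let $\chi(c)$ be the average of $b_x^2$ over the coordinates that have not arrived, with $\chi=1$ if there are none. Condition on the unlabelled set of arrival times. Each arrival removes a uniform coordinate from this average and adds information about the others. Hence $\chi$ is a submartingale.

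Except with probability $e^{-\gamma N}$, a fixed positive fraction of the coordinates has not arrived by time $R+w$. On that event $\chi\le C\bar q$ and $1-\chi\le C(1-\bar q)$. Arrivals occur at rate $O(N)$. Therefore
$$\mathbb E\sum_{(R-w,\,R+w]}\chi(1-\chi)\le C\sigma^{10}\Lambda,\qquad \mathbb E\,\chi(c_*)(1-\chi(c_*))\le C\sigma^8.\tag{20}$$
Here and below, sums run over arrivals, with $\chi$ evaluated just before each one.

When $x$ arrives, $\Psi$ increases by $\log(1+b_xY_x)$. The conditional mean of this increment is $\rho$ times the average of $\phi(b_x)$ over the waiting coordinates. By (7), that mean is at most $\chi$ and at least $\rho-Cn(1-\chi)$. The increments of $Z$ are i.i.d. with mean $\rho$. All increments are $O(n)$, and the expected number of arrivals in the window is $O(Nw)$. By (5) and the $L^2$ bound for martingales,
$$\begin{aligned}\Psi(c_*)&\le\Psi(R-w)+\Sigma_1+\mathrm{Err},&\qquad \Sigma_1&=\sum_{(R-w,\,c_*]}\chi,\\ \Phi(c_*)&\le\Phi(R+w)+Cn\,\Sigma_2+\mathrm{Err},&\Sigma_2&=\sum_{(c_*,\,R+w]}(1-\chi),\end{aligned}$$
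where $\mathrm{Err}\ge0$ and $\mathbb E\,\mathrm{Err}\le Cn\sqrt{Nw}$. The hypothesis and the bound $\mathbb E2^{-\Psi}\le1$ show that $\mathbb E\,\Psi(R-w)_+$ and $\mathbb E\,\Phi(R+w)$ are $O(N^{1/3})$.

*Step 3: one of $\Phi$ and $\Psi$ is small.* Define the events
$$\mathcal E_1=\{\chi(c_*)\le\tfrac34\},\qquad \mathcal E_2=\{\chi\ge\tfrac12\text{ throughout }[c_*,R+w]\}.$$
Since $1-\chi$ is a nonnegative supermartingale, (20) gives
$$\mathbb E[\Sigma_1;\mathcal E_1]\le4\,\mathbb E[\Sigma_1(1-\chi(c_*))]\le C\sigma^{10}\Lambda.$$
It also gives $\mathbb E[\Sigma_2;\mathcal E_2]\le C\sigma^{10}\Lambda$ directly. By the maximal inequality for supermartingales, the probability that neither event occurs is at most $2\,\mathbb E[1-\chi(c_*);\mathcal E_1^c]\le C\sigma^8$.

The Efron–Stein inequality gives $\operatorname{Var}\Phi=O(n^2N)$, so $\|\Phi(c_*)\|_2\le Cn\Lambda$. Use the bound on $\Psi$ on $\mathcal E_1$, the bound on $\Phi$ on $\mathcal E_2$, and Cauchy–Schwarz elsewhere. We obtain
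$$\mathbb E\min(\Phi,\Psi)(c_*)\le C\big(N^{1/3}+n\sqrt{Nw}+n\sigma^{10}\Lambda+n\sigma^4\Lambda\big)\le C\sigma^3\Lambda.$$

By (5), $\min(\Phi,\Psi)=\Phi-(m-Z)_+$. Moving from $c_*$ to $R$ changes both $\mathbb E\Phi$ and $\mathbb E(m-Z)_+$ by $O(\sigma^2\Lambda)$. So at $c=R$,
$$Ng(R)=\mathbb E\Phi\le\mathbb E(m-Z)_++C\sigma^2\Lambda.$$
Here $Z$ has mean $m$ and variance $O(N)$. Hence $\Lambda=O(\sqrt N)$, and the proposition follows. ∎

## 9. Proofs of the main results

### Proof of Theorem 1

Let $\kappa$ be as in Proposition 15. By Proposition 14 and Lemma 5(a), the hypothesis of Proposition 15 holds for $\sigma=1/n$. We obtain channels with $\sigma=1/n$ and $g(R)=O(N^{-1/2})$.

By (9), these channels have $h=O(N^{-1/4})$ when $|c-R|\ge N^{-1/4}$. Integrating Lemma 13 as before gives $g(R\pm N^{-\gamma_1})\le2N^{-2/3}$ for a constant $0<\gamma_1\le\frac1{10}$. By Lemma 5(a), we may apply Proposition 15 a second time, now with $\sigma=N^{-\gamma_1/\kappa}$.

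Let $S$ contain each point independently with probability $R$, and let $\operatorname{rk}S$ be the rank of its columns. For the erasure channel of capacity $R$ we have $H(X\mid Y)=\mathbb E(m-\operatorname{rk}S)$. Lemma 5(a) therefore gives
$$\mathbb E(m-\operatorname{rk}S)\le\mathbb E(m-Z)_++\sigma\sqrt N.$$

Each summand $\log(1+\tau_x)$ of $Z$ has mean $R$. With probability $R+O(\sigma n)$ it equals $1-O(\sigma)$. With probability $O(\sigma)$ it takes other nonzero values, all of size $O(n)$. Otherwise it is zero. So it can be coupled to a Bernoulli$(R)$ variable with mean square difference $O(\sigma n^2)$. Using independent couplings, we get $\mathbb E\big|Z-|S|\big|\le Cn\sqrt{\sigma N}$. Thus
$$\mathbb E\big[\min(m,|S|)-\operatorname{rk}S\big]\le N^{1/2-\gamma}.\tag{21}$$

The sequence $\Delta_k=\min(m,k)-\mathbb E\operatorname{rk}S_k$ is nonnegative and $1$-Lipschitz. With $t=\min(\Delta_m/2,\sqrt N)$, the left side of (21) is at least $t\,\mathbb P(||S|-m|\le t)\gtrsim t^2/\sqrt N$. Hence $\Delta_m\le N^{1/2-2\varepsilon}$ for a constant $\varepsilon>0$.

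It remains to remove this deficiency. A word of weight $w$ vanishes on $S_m$ with probability at most $(1-R)^w$, and nonzero words have weight at least $N^{0.4}$. By Lemma 4, except with probability less than $1/N$, every nonzero word vanishing on $S_m$ has weight above $N^{1-\varepsilon}$. On that event, each further point raises the rank with probability at least $N^{-\varepsilon}$ until the rank is full. Therefore
$$\mathbb E(k_+-m)\le N^\varepsilon\Delta_m+1\le N^{1/2-\varepsilon}+1.$$

A set is independent exactly when its complement is spanning for the dual code $\mathrm{RM}(n,n-d-1)$. Applying the last bound to that code, with the order reversed, bounds $\mathbb E(m-k_-)$. ∎

### Proof of Corollary 2

Take $\gamma$ from Theorem 1 and put $t=N^{1/2-\gamma/2}$. The unerased set has the law of $S_k$, where $k\sim\mathrm{Bin}(N,1-p)$ is independent of the order. Decoding fails exactly when $k<k_+$. Markov's inequality gives $\mathbb P(k_+>m+t)\le N^{-\gamma/2}$. Also $\mathbb P(m\le k\le m+t)=O(t/\sqrt N)$, uniformly in $p$. ∎

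### Proof of Theorem 3

As in [BV], $T(n,d)$ is the number of regions of the real arrangement with normals $x^{\le d}$, and independence over $\mathbb F_2$ implies independence over $\mathbb R$. Fix an order on the cube. A *broken circuit* is a minimal dependent set, over $\mathbb R$, with its least element removed. By the theorems of Whitney and Zaslavsky [St], the number of regions equals the number of sets containing no broken circuit.

Suppose that an independent set $I$ contains a broken circuit, with removed element $x$. Then $I\cup\{x\}$ contains a unique circuit, and its least element is $x$. So, after choosing one such $x$ for each $I$, the map $I\mapsto I\cup\{x\}$ is an injection into the dependent sets.

Let $|d-n/2|\le A\sqrt n$. With $\gamma$ from Theorem 1, put $\varepsilon=N^{-\gamma/2}$ and $k_0=m-\lceil N^{1/2-\gamma/2}\rceil-1$. For $k\le k_0+1$, at most an $\varepsilon$ fraction of the $k$-sets are dependent. So for each $k\le k_0$, at least
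$$(1-\varepsilon)\binom Nk-\varepsilon\binom N{k+1}\tag{22}$$
sets of size $k$ contain no broken circuit. Summing over $k$ gives
$$2^{-N}T\ge\mathbb P\big(\mathrm{Bin}(N,\tfrac12)\le k_0\big)-2\varepsilon\ge2^{-N}Q-O(\varepsilon).$$

Taking $A=1$ proves the first assertion for $d=\lfloor n/2\rfloor$ and $d=\lceil n/2\rceil$. By Hoeffding's inequality, $2^{-N}Q\le e^{-\gamma N/n}$ for $d<\lfloor n/2\rfloor$, and $2^{-N}Q\ge1-e^{-\gamma N/n}$ for $d\ge\lceil n/2\rceil$. The other degrees now follow from (1) and the monotonicity of $T$ in $d$.

For odd $n$ and $d=(n-1)/2$ we have $m=N/2$, so $2^{-N}Q=\frac12$ exactly. Together with the preceding estimates, this proves the Wang–Williams conjecture, and $T\sim Q$ for $d\ge(n-1)/2$.

For the last assertion we may assume $m<N/2$. Then $Q\le2N\binom Nm$, while (22) with $k=k_0$ gives $T\ge\frac12\binom N{k_0}$. Consecutive binomial coefficients in this range have bounded ratio. Hence $\log(Q/T)=O(n+m-k_0)$. ∎
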